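\documentclass[letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,titlesec,tikz-cd}
\usepackage[margin=1in]{geometry}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{1em}{}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
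\newcommand{\ft}{\mathfrak{t}}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Sing}{SS}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{The Verlinde formula for automorphic sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Betti geometric Langlands program predicts that the category of nilpotent sheaves on the stack of $G$-bundles can be computed by breaking the curve into pieces. To a nodal degeneration Nadler and Yun attached a gluing functor, defined on the tensor product over affine Hecke categories of the categories of the two components, and they conjectured that it is an equivalence. We prove this conjecture for every connected reductive group and in every genus. The main step is to show that the projector onto nilpotent sheaves can be built from modifications of bundles on a small part of the curve. As an application, we express the automorphic category of any curve in terms of automorphic categories of the projective line.
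\end{abstract}

\section{Introduction}

\subsection{} We work over $\C$. Let $G$ be a connected reductive group, with a maximal torus and a Borel subgroup $T \subset B$. A \emph{sheaf} is an unbounded complex of sheaves of $\C$-vector spaces in the classical topology, with no finiteness condition, and categories are $\infty$-categories. For a smooth projective curve $X$, let $\sA(X)$ be the category of sheaves on $\Bun_G(X)$ with singular support in the global nilpotent cone. For a finite set $R \subset X$, let $\sA(X,R)$ be the analogous category for bundles with a reduction to the unipotent radical of $B$ along $R$. The universal monodromic affine Hecke category $\sH$ acts on $\sA(X,R)$ at each point of $R$.

\subsection{} \label{setting} Campbell \cite{Cam} obtains a local acyclicity theorem on Drinfeld's compactification by letting the curve that carries the $B$-bundle grow rational components, while the $G$-bundle stays on a fixed smooth curve. Here we determine what happens to the automorphic category when the $G$-bundle also lives on the degenerating curve.

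Let $\fX$ be a flat projective family of curves over $\mathbb{A}^1$, or over a Zariski neighborhood of the ray $\R_{\geq 0}$. Assume that its total space is smooth, that the fibers $X_t$ for $t \neq 0$ are smooth and connected, and that $X_0$ is the union of two smooth curves $X_-$ and $X_+$ meeting transversely along a finite set $R$. Nadler and Yun \cite{NY1} define a category $\sA(\fX_{>0})$ of nilpotent sheaves for the family over $\R_{>0}$, and construct a \emph{gluing functor}
\[ \alpha : \sA(X_-,R) \underset{\sH^{\otimes R}}{\otimes} \sA(X_+,R) \longrightarrow \sA(\fX_{>0}). \]
Conjecture 1.4.6 of \cite{NY1} asserts that $\alpha$ is an equivalence. We prove this conjecture in Theorem \ref{main} below. For every $t > 0$ it gives the Verlinde formula
\[ \sA(X_t) \;\simeq\; \sA(X_-,R) \underset{\sH^{\otimes R}}{\otimes} \sA(X_+,R). \]
Taking $X_- = X_+ = \mathbb{P}^1$, we find that the automorphic category in any genus is determined by genus zero (Corollary \ref{genuszero}).

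A formula of this kind was proposed by Ben-Zvi and Nadler \cite{BN1}, who proved its spectral counterpart in \cite{BN2}. It is one of the alternative routes to the geometric Langlands conjecture discussed in \cite{GR}. On the automorphic side, the closest earlier results known to us are the construction of $\alpha$, the criterion for commuting nearby cycles on which it rests \cite{N2}, and the theorem of F{\ae}rgeman and Kj{\ae}rsgaard \cite{FK} that $\sA(X)$ is locally constant as long as $X$ remains smooth. Our proof does not use the geometric Langlands equivalence.

\subsection{} Nadler and Yun realize the bar complex of the tensor product by nearby cycles, and we take that result as input (see \ref{input}). They suggest that their conjecture should follow from a base change identity. We prove such an identity in Theorem \ref{bc}: nearby cycles at one node commute with the \emph{left adjoint} of nearby cycles at another.

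The left adjoint involves the projector onto nilpotent sheaves. In \cite{AGKRRV} and \cite{FK} that projector is a colimit of Hecke functors over the whole curve, which is hard to control as a node forms. We construct it differently. The nilpotence condition, together with the condition in the direction that smooths a node, can be tested by regluing bundles along circles around that node. The tests are integrals over Hilbert cubes in a loop group, and they do not depend on the rest of the curve or of the bundle. This uniformity comes from an estimate for holomorphic discs in the nilpotent cone (Lemma \ref{estimate}). Tests at disjoint circles commute, and base change follows.

The method also gives a short new proof of the theorem of \cite{FK}, which we include (Proposition \ref{lc}) because we need it without their assumptions on $G$ and on the genus. Describing a singular support condition as orthogonality to test objects is a standard device, see for instance \cite{N1}. Moment maps for loop groups are used to express such conditions in \cite{T}.

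\section{The nilpotent cone of a degenerating family}

\subsection{} As in \cite{NY1}, fix a homomorphism $\eta : \mu_k \to T$ whose centralizer in $G$ is $T$. A \emph{twisted curve} is a projective nodal curve with a balanced $\mu_k$-orbifold structure at each node. All $G$-bundles on twisted curves are required to have type $\eta$ on a chosen branch of each node.

For $|t| < 1/4$ put
\[ N_t = \{ (u,v) \in \C^2 : uv = t,\ |u| \leq 1,\ |v| \leq 1 \}. \]
The \emph{neck} with parameter $t$ is $[N_t/\mu_k]$, where $\zeta(u,v) = (\zeta u,\zeta^{-1}v)$. The \emph{disc} with parameter $t$ is the image of $N_t$ under $u+v$. We call both of them \emph{plugs}. The \emph{standard bundle} on a neck is the one defined by $\eta$, and on a disc it is the trivial bundle.

The functions $u$ and $v$ give boundary collars independent of $t$. Sewing plugs to all the boundary circles of a fixed compact bordered Riemann surface $W$ therefore produces a holomorphic family of twisted curves over a polydisc. Varying the parameter of a neck smooths a node, and varying that of a disc is a Schiffer variation. A quadratic differential with sufficiently many zeros vanishes, so every twisted curve has a versal deformation of this form.

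\begin{definition}
A smooth complex-valued function $t$ on a real manifold is \emph{slow} if $dt$ vanishes where $t$ does, and $|t|^{-1/2}dt$ extended by zero is continuous. A \emph{family} over a real manifold $S$ is a family of connected twisted curves which, locally on $S$, is obtained by sewing plugs whose parameters are smooth functions, those of the necks being slow.
\end{definition}

Slowness is preserved by pullback, by products, and by multiplication by nowhere vanishing smooth functions. The basic example, with $c>0$ a small constant, is
\[ b(r) = c\,e^{-1/r} \quad (r > 0), \qquad b(r) = 0 \quad (r \leq 0). \]

Let $\sB \to S$ be the stack of $G$-bundles on the fibers of a family. Locally it is pulled back from an analytic stack smooth over a polydisc. It therefore has local charts $U_0 \times S$, where $U_0$ is a complex manifold giving a holomorphic chart of each fiber.

\subsection{} Choose a faithful representation of $G$ in which $\fn = [\fb,\fb]$ is strictly upper triangular, and identify $\fg$ with $\fg^*$ by the trace form. A covector on a fiber $\Bun_G(X)$ of $\sB$ is the real part of a Higgs field $\varphi \in H^0(X,\fg_\sP \otimes \omega_X)$.

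Let $\widetilde{X}$ be the normalization of $X$. By slowness, a tangent vector to $\sB$ at $(X,\sP)$ does not smooth any node to first order. It therefore defines a deformation of the pair $(\widetilde{X},\sP)$, that is, a class in $H^1(\widetilde{X},\At(\sP))$, where $\At$ denotes the Atiyah algebra.

\begin{definition}
The cone $\Lambda \subset T^*\sB$ consists of the pullbacks of the real parts of those linear forms on $H^1(\widetilde{X},\At(\sP))$ which vanish on the image of $H^1(\widetilde{X},\At(\sP_B))$ for some $B$-reduction $\sP_B$ over $\widetilde{X}$.
\end{definition}

For a family of smooth curves this is the universal nilpotent cone of \cite{NY1,NY2}. By Serre duality, the linear forms in question are given by sections $\varphi$ of $\fn_{\sP_B} \otimes \omega_{\widetilde{X}}$, regarded as maps
\[ \widetilde{\varphi} : \At(\sP) \longrightarrow \At(\sP)/\At(\sP_B) = (\fg/\fb)_{\sP_B} \longrightarrow \omega_{\widetilde{X}}. \]
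Every nilpotent Higgs field on $X$ occurs. Indeed, its residue at a node lies in $\fg^\eta = \ft$ and hence is zero, and a reduction with $\varphi \in \fn_{\sP_B}$ exists generically and extends over $\widetilde{X}$. When $S$ is a point, $\Lambda$ is thus the nilpotent cone. It is the smooth pullback of the nilpotent cone of $\widetilde{X}$, so it is a complex conic Lagrangian \cite{Gin,NY2}.

\subsection{} Let $\varphi$ be a holomorphic $\fg$-valued $1$-form on a disc. Call it \emph{triangular} if there is a holomorphic map $g$ from the disc to $G$ such that $\Ad_g^{-1}\varphi$ takes values in $\fn$. In that case consider the quadratic differential
\[ \theta(\varphi) = \tr(\varphi \cdot dg\, g^{-1}). \]
The point of the next lemma is that no bound on $g$ is assumed.

\begin{lemma} \label{estimate}
The differential $\theta(\varphi)$ is independent of $g$. If triangular forms $\varphi_j$ converge locally uniformly to a triangular form $\varphi$, then $\theta(\varphi_j) \to \theta(\varphi)$ locally uniformly. There is a constant $c_G$ such that, if $\varphi = \phi\,dz$ is triangular on a neighborhood of the closed unit disc, then
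\[ |(\theta(\varphi)/dz^2)(0)| \leq c_G \max_{|z| = 1} \|\phi(z)\|. \]
\end{lemma}

\begin{proof}
We first prove the inequality for an arbitrary choice of $g$. We use a holomorphic version of the Kraft--Procesi factorization of a nilpotent matrix \cite{KP}.

Let $n$ be the dimension of the representation, and let $E_i$ be the subbundle spanned by the first $i$ columns of $g$. Then $\phi E_{i+1} \subset E_i$. A positive definite real-analytic matrix function on the circle has the form $h^*h$, with $h$ holomorphic and invertible on the closed disc \cite[\S 8.1]{PS}. Hence $E_i$ has a holomorphic frame $a_i$ which is orthonormal along the circle. We take $a_n = 1$. Define holomorphic matrices $x_i,y_i$ by
\[ a_i = a_{i+1}x_i, \qquad \phi\, a_{i+1} = a_i y_i. \]
On the circle $\|x_i\| = 1$ and $\|y_i\| \leq \|\phi\|$. By the Cauchy estimates, the function $\Sigma = \sum_{i=1}^{n-1} \tr(y_i x_i')$ satisfies $|\Sigma(0)| \leq n^2 \max \|\phi\|$.

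Let $\phi_i$ be the matrix of $\phi|_{E_i}$ in the frame $a_i$, so that $y_ix_i = \phi_i$ and $x_iy_i = \phi_{i+1}$. If every $a_i$ is replaced by $a_ih_i$, the $i$-th term of $\Sigma$ changes by
\[ \tr(\phi_i h_i'h_i^{-1}) - \tr(\phi_{i+1}h_{i+1}'h_{i+1}^{-1}). \]
Since $\phi_1 = 0$, the sum changes by $-\tr(\phi\, h_n'h_n^{-1})$. For the frames formed by the columns of $g$, the $x_i$ are constant and $h_n = g$. Therefore $\Sigma = \tr(\phi\, g'g^{-1})$, which proves the inequality.

Now let $\varphi_j \to \varphi$, with any choices of $g_j$ and $g$. For a constant $h \in T$, the difference $\theta(\varphi_j) - \tr(\varphi_j \cdot dg\,g^{-1})$ equals $\theta(\Ad_{hg^{-1}}\varphi_j)$, computed using $hg^{-1}g_j$. The forms $\Ad_{hg^{-1}}\varphi_j$ converge to $\Ad_h(\Ad_g^{-1}\varphi)$. This can be made arbitrarily small on a given compact set, because $T$ contracts $\fn$. The inequality then shows that $\theta(\varphi_j) \to \theta(\varphi)$. Taking $\varphi_j = \varphi$ gives the independence of $g$.
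\end{proof}

\subsection{} \label{split} A family over a product $S_1 \times S_2$ of Euclidean spaces is \emph{split} if it is obtained by sewing plugs of two types, where the parameters of the plugs of type $i$ depend only on $S_i$. By cutting additional discs with parameter $0$ out of $W$, we always arrange that every component of $W$ borders plugs of both types. Locally, every family is split with $S_2$ a point. A \emph{slice of type 1} is the restriction of $\sB$ to some $S_1 \times \{s_2\}$. Each slice has its own cone $\Lambda$. We describe the following constructions for type 1; those for type 2 are symmetric.

A function on a circle is of \emph{Wiener class} if its Fourier series converges absolutely. Let $p : \sZ \to \sB$ be the topological stack of bundles equipped with an isomorphism with the standard bundle over the plugs of type 1, holomorphic in the interior and of Wiener class on the boundary. Let $LG$ be the Banach Lie group of Wiener class automorphisms of the standard bundle over the boundary of these plugs, and put $\LL = S_1 \times LG$. An element $(\sigma,\gamma) \in \LL$ acts on $\sZ$ by removing the plugs with parameter $s_1$, and sewing in the plugs with parameter $s_1 + \sigma$, with the standard bundle attached by means of $\gamma$.

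We call a map to a manifold a \emph{submersion} if, locally on the source, it is a projection whose fiber is a convex subset of a Banach space. A representable map to $\sB$ is a submersion if it is so over every chart. The following is the usual loop group description of bundles \cite[\S 8.11]{PS}, with parameters.

\begin{lemma} \label{sewing}
The map $p$ is a surjective submersion, and $\LL$ acts continuously on $\sZ$. For $z \in \sZ$ the map $\ell \mapsto p(\ell z)$ is smooth, and its differential along $LG$ is the \v{C}ech coboundary. Over a chart, $p$ has local sections along which this map is jointly smooth in $\ell$ and the point of the chart.
\end{lemma}

\begin{proof}
Holomorphic functions on $N_t$ with boundary values of Wiener class form a Banach algebra $A_t$. The monomials $u^n,v^n$ identify $A_t$ with a fixed space $\ell^1$, on which the product depends holomorphically on $t$. Since $G$ is smooth and affine, the implicit function theorem shows that the groups $G(A_t)$ form a Banach manifold submersive over the $t$-disc. The same is true of their invariants under $\mu_k$ or under $u \leftrightarrow v$, which are the automorphism groups of the standard bundles. A bundle on a plug is standard by the Oka principle, and an isomorphism with the standard bundle extends to nearby members of a family. This proves the first assertion.

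A family of Wiener class loops is locally the product of a fixed real-analytic loop and a family close to the identity. The latter has a Birkhoff factorization depending holomorphically on the loop. Hence sewing produces families of holomorphic bundles.

Finally, trivialize over $W$ and over all the plugs. A continuous family of bundles is then locally given by a map to the Banach manifold of plug parameters and gluing loops. The linearized action of the gauge groups of the pieces is the \v{C}ech differential, which is Fredholm. A finite-dimensional transversal is thus a chart, and the implicit function theorem moves nearby loops into it holomorphically. This gives the continuity and smoothness assertions.
\end{proof}

Let $V$ be the Lie algebra of $\LL$, regarded as a real Banach space. For $z \in \sZ$ and a covector $\xi$ at $p(z)$ on the slice through that point, let $\mu_z(\xi) \in V^*$ be its pullback along $\ell \mapsto p(\ell z)$. The map $\mu_z$ is injective, because a Higgs field is determined by its restriction to the plugs of type 1.

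Let $e_1,e_2,\ldots$ enumerate a basis of $S_1$ together with the loops $(1+n^2)^{-1}u^na$ on the various boundary circles. Here $u$ is the coordinate on the circle, $n \in \mathbb{Z}$, and $a$ runs through a fixed real basis of $\fg$, or of the appropriate $\mu_k$-eigenspace in the case of a neck. The Hilbert cube
\[ K = \Big\{ \sum x_je_j : |x_j| \leq 1 \Big\} \]
is compact in $V$. Let $V_K \subset V$ be the Banach space with unit ball $K$. It is a Banach Lie algebra, since the convolution square of $(1+n^2)^{-1}$ is $O((1+n^2)^{-1})$. For $\zeta \in V^*$ put $\|\zeta\| = \max_K \zeta$.

\begin{proposition} \label{closed}
Let $z_j$ and $z$ be points of $\sZ$ such that the images of $z_j$ in $S_1$ converge to the image of $z$. Let $\xi_j$ and $\xi$ be covectors on the slices at $p(z_j)$ and $p(z)$. If $\xi_j \in \Lambda$ and $\|\mu_{z_j}(\xi_j) - \mu_z(\xi)\| \to 0$, then $\xi \in \Lambda$. Moreover, an element of $\Lambda$ is determined by its Higgs field.
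\end{proposition}

Note that the bundles $p(z_j)$ are not assumed to converge, or even to stay in a bounded part of $\sB$.

\begin{proof}
We begin by computing $\mu_z(\xi)$ on a vector $\partial \in S_1$ when $\xi \in \Lambda$. Use $z$ to write the Higgs field $\varphi$ as a $\fg$-valued form on each plug. The variation of the parameter $t$ of a plug is represented by a vector field $\nu$ near a circle, lifted to the Atiyah algebra by the standard trivialization. For a neck with $t \neq 0$ we may take $\nu = t^{-1}u\partial_u$ on $|u| = |t|^{1/2}$. For a disc we may use the circle $|u| = 3/4$, with $\nu$ depending continuously on $t$. If the $B$-reduction is locally given by $g$, this lift differs from one preserving the reduction by $\nu(g)g^{-1}$. Applying $\widetilde{\varphi}$, and orienting the circles suitably, we get
\begin{equation} \label{tau}
\mu_z(\xi)(\partial) = \operatorname{Re} \sum_{\text{plugs}} \frac{\partial t}{2\pi i} \oint \nu \cdot \theta(\varphi).
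\end{equation}
A neck with $t = 0$ contributes nothing, since $\partial t = 0$ there. By Lemma \ref{estimate}, the right side depends only on $\varphi$, which proves the last assertion.

Now consider the given sequence. On each plug, after pulling back to $N_{t_j}$, write
\[ \varphi_j = \phi_j\,\frac{du}{u}, \qquad \phi_j = \phi_{j,0} + \sum_{n>0} (\phi_{j,n}u^n + \phi_{j,-n}v^n), \]
and similarly for $\varphi$. These coefficients are read off by pairing with the $e_i$. The hypothesis therefore gives $|\phi_{j,n} - \phi_n| \leq \epsilon_j(1+n^2)$ with $\epsilon_j \to 0$. So $\varphi_j \to \varphi$ locally uniformly on $|t| < |u| < 1$ and on $|t| < |v| < 1$. It follows that $\varphi$ is nilpotent on the plugs of type 1, and hence everywhere.

It remains to show that each term of (\ref{tau}) for $\varphi_j$ converges to the corresponding term for $\varphi$. For a disc, or a neck with $t \neq 0$, this is Lemma \ref{estimate}. Consider a neck with $t = 0$, where we may assume $t_j \neq 0$. On the annulus $|t_j|^{1/2}/3 \leq |u| \leq 3|t_j|^{1/2}$ we have $\phi_j - \phi_{j,0} = O(|t_j|^{1/2})$. The constant $\phi_{j,0}$ lies in $\ft$, while $\phi_j$ is nilpotent. Since $\ft$ and the nilpotent cone of $\fg$ are closed cones meeting only at $0$, also $\phi_{j,0} = O(|t_j|^{1/2})$. Apply the inequality of Lemma \ref{estimate} in the coordinate $\log u$. It shows that the term is $O(|\partial t_j|\,|t_j|^{-1/2})$, which tends to zero by slowness.
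\end{proof}

\subsection{} Take $S_2$ to be a point and let the $z_j$ lie on a local section of $p$. The proposition then shows that $\Lambda$ is closed for any family. It also shows that $\Lambda$ is non-characteristic over $S$: it contains no nonzero covector pulled back from $S$. We put
\[ \sA(S) = \{ F \in \Sh(\sB) : \Sing(F) \subset \Lambda \}. \]
We use the results of \cite{KS} for unbounded complexes, as is permitted by \cite{RS}. Pullback along any smooth map $S' \to S$ is non-characteristic, so it defines a colimit-preserving functor $\sA(S) \to \sA(S')$. For a projection $S \times \R^m \to S$ this functor is an equivalence, since all objects of the target are locally constant along $\R^m$.

\begin{lemma} \label{nearby}
Suppose that a family over $S' \times \R$ is pulled back from a holomorphic family by a map depending on $r \in \R$ only through $b(r)$. Then restriction $\sA(S' \times \R) \to \sA(S' \times \R_{>0})$ is an equivalence. Under it, restriction to $r = 0$ corresponds to nearby cycles.
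\end{lemma}

\begin{proof}
Let $j$ be the inclusion of $\{r > 0\}$ into $\{r \geq 0\}$, and let $F \in \sA(S' \times \R)$. Since $\pm dr \notin \Sing(F)$, the restriction of $F$ to each of $\{r \geq 0\}$ and $\{r \leq 0\}$ is the $*$-extension from the interior. Also $F$ is constant in $r$ for $r < 0$. Hence $F$ is the pullback of $j_*j^*F$ along $r \mapsto \max(r,0)$.

The composition of $j_*$ with this pullback is fully faithful. So it remains to check that, for $F_+ \in \sA(S' \times \R_{>0})$, the resulting sheaf $F$ has singular support in $\Lambda$. Work in a product chart. For $\epsilon > 0$ define $\rho(r,\epsilon) > \max(r,0)$ by $\rho(\rho - r) = \epsilon$. The map $(r,\epsilon) \mapsto (\rho,\rho-r)$ extends to a homeomorphism from the closed half-plane to the closed quadrant. It follows that $F$ is the nearby cycles sheaf of $\rho^*F_+$ at $\epsilon = 0$.

By \cite[Theorem 6.3.1 and Corollary 6.4.4]{KS}, the set $\Sing(F)$ consists of limits of covectors $\xi' + (\partial_r\rho)\,\tau\,dr$, where $\xi' + \tau\,dr \in \Lambda$ lies over $\rho(r,\epsilon)$. We have $0 < \partial_r\rho < 1$. Since $\Lambda$ is closed and non-characteristic, and $\tau = 0$ on $\Lambda$ over $r \leq 0$, all such limits lie in $\Lambda$.
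\end{proof}

\section{The nilpotent projector and base change}

\subsection{} Some of our spaces are infinite-dimensional, so we specify the sheaf theory. For a topological space $M$, the category $\Sh(M)$ consists of sheaves with values in the derived category of vector spaces, \emph{not} required to be hypercomplete. It extends to topological stacks by descent. For a compact pair $C' \subset C$ we write $\Gamma(C,C';-)$ for relative cohomology. We use three facts, for which see \cite[\S\S 6.5, 7.3]{L} and \cite{V}.

\begin{itemize}
\item[(S1)] If $C$ is compact Hausdorff, then $\Sh(M \times C) = \Sh(M) \otimes \Sh(C)$, and $\Gamma(C,-)$ preserves colimits. Thus $\Gamma(C,C';-) : \Sh(M \times C) \to \Sh(M)$ preserves colimits and commutes with all colimit-preserving functors in the variable $M$, in particular with pullbacks.
\item[(S2)] For a submersion $f$, the functor $f^*$ has a left adjoint $f_\sharp$, which commutes with base change to locally compact Hausdorff spaces.
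\item[(S3)] Suppose that a sheaf is obtained from a sheaf $F$ on $\sB$, or on a slice, by a functor preserving limits and bounded below objects. Then it vanishes if its stalks do. Indeed $F = \lim \tau^{\geq -m}F$, so the sheaf in question is hypercomplete.
\end{itemize}

We also recall the description of singular support by cones. Let $F$ be a sheaf on an open neighborhood of $0$ in a finite-dimensional vector space. Let $\xi$ be a nonzero linear form, and $\Pi$ a compact convex subset of $\{\xi = -1\}$. Put
\[ I(x,\delta) = \Gamma(x + [0,\delta]\Pi,\ x + \delta\Pi;\ F). \]
\begin{itemize}
\item[(M1)] If for some $\delta > 0$ we have $I(x,\delta + \xi(x)) = 0$ for all $x$ near $0$, then $(0,\xi) \notin \Sing(F)$ \cite[Proposition 5.1.1]{KS}.
\item[(M2)] If every nonzero element of $\Sing(F)$ over a neighborhood of $x + [0,\delta]\Pi$ takes both positive and negative values on $\Pi$, then $I(x,\delta) = 0$. This is the microlocal Morse lemma for the function $\xi$, applied to $F$ tensored with the constant sheaf on the cone \cite[Propositions 5.4.14 and 5.4.17]{KS}.
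\end{itemize}

\subsection{} For the rest of this section we fix a split family over $S = S_1 \times S_2$. Let $\sC_i \subset \Sh(\sB)$ consist of the sheaves whose restriction to every slice of type $i$ has singular support in the cone $\Lambda$ of that slice. It is a stable subcategory closed under colimits.

\begin{lemma} \label{slices}
We have $\sA(S) = \sC_1 \cap \sC_2$.
\end{lemma}

\begin{proof}
We have already seen that $\sA(S) \subset \sC_i$. Let $F \in \sC_1 \cap \sC_2$ and $\xi \notin \Lambda$. Since elements of $\Lambda$ are determined by their Higgs fields, the restriction $\xi'$ of $\xi$ to one of the two slices lies outside the cone of that slice. The union of the cones of the slices of that type is closed, because $\Lambda$ is closed and non-characteristic.

In a product chart choose a large polytope $\Pi \subset \{\xi = -1\}$ tangent to the slice. A nonzero covector on the slice which does not change sign on $\Pi$ is close in direction to $\pm\xi'$. So (M2) applies on all nearby slices, and (M1) gives $\xi \notin \Sing(F)$.
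\end{proof}

\subsection{} A \emph{test} $\tau$ of type 1 consists of an open set $J \subset S_1$, compact convex subsets $C' \subset C$ of a Banach space, and a continuous map $C \to \LL$. Let $\sZ_J \subset \sZ$ be the preimage of $J$, and define
\[ q : \sZ_J \times C \longrightarrow \sB, \quad q(z,c) = p(cz), \qquad \Phi_\tau(F) = \Gamma(C,C';q^*F) \in \Sh(\sZ_J). \]
The map $(z,c) \mapsto (cz,c)$ is an open embedding into $\sZ \times C$. Hence $q$ is a submersion, and so is its restriction $q'$ to $\sZ_J \times C'$. By (S1) and (S2), the functor $\Phi_\tau$ preserves colimits and has the left adjoint
\begin{equation} \label{adjoint}
\Phi_\tau^L(A) = \cone\big(q'_\sharp \mathrm{pr}^*A \longrightarrow q_\sharp \mathrm{pr}^*A\big),
\end{equation}
where $\mathrm{pr}$ denotes the projections to $\sZ_J$.

\begin{proposition} \label{tests}
There is a set $\Theta_1$ of tests of type 1 such that the following are equivalent for $F \in \Sh(\sB)$:
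\begin{itemize}
\item[(i)] $F \in \sC_1$;
\item[(ii)] for every $\tau \in \Theta_1$ the stalks of $\Phi_\tau(F)$ vanish;
\item[(iii)] for every $\tau \in \Theta_1$ we have $\Phi_\tau(F) = 0$.
\end{itemize}
\end{proposition}

\begin{proof}
Conditions (ii) and (iii) are equivalent by (S3). Fix $z \in \sZ$ and a covector $\xi \notin \Lambda$ on the slice at $p(z)$. We will construct tests with two properties: their vanishing at $z$ excludes $\xi$ from the singular support of $F$ on the slice, and they vanish at all points when $F \in \sC_1$. We can then take $\Theta_1$ to be the union of these tests over all $(z,\xi)$.

\emph{Step 1: coordinates.} Let $\pi_n$ be the coordinate projection of $V$ onto the span $V_n$ of $e_1,\ldots,e_n$. Choose a chart $U$ of the slice which has minimal dimension at $p(z)$. Since $\mu_z$ is injective, $v \mapsto p(\exp(v)z)$ lifts near $0$ to a map $f$ to $U$ with surjective differential. Choose $n$ so that $df_0$ is already surjective on $V_n$. After multiplying $U$ by a Euclidean space and adding linear components to $f$, we may identify $U$ with a neighborhood of $0$ in $V_n$ in such a way that $f|_{V_n}$ is the identity. Thus $\xi$ becomes a nonzero linear form on $V_n$.

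The map $\Psi = f + (\mathrm{id} - \pi_n)$ is a local diffeomorphism of $V$. Put $\kappa = \exp \circ \Psi^{-1}$, and for any $z' \in \sZ$ put
\[ f_{z'}(v) = p(\kappa(v)z'). \]
Then $f_z = \pi_n$ in the chart $U$. If $D(v) : V \to V$ is the right logarithmic derivative of $\kappa$, we have
\[ (df_{z'})_v^*\,\xi' = \mu_{\kappa(v)z'}(\xi') \circ D(v). \]
Recall that $V_K$ is a Banach Lie algebra, and note that $\Psi^{-1} - \mathrm{id}$ takes values in $V_n$. It follows that for small $v \in V_K$ the operator $D(v)$ restricts to an automorphism of $V_K$, depending continuously on $v \in V_K$ in the operator norm.

\emph{Step 2: separation from $\Lambda$.} Put $\zeta_0 = \xi \circ \pi_n = \mu_z(\xi) \circ D(0)$. We claim that there are $\epsilon > 0$ and a neighborhood $J$ of the image of $z$ in $S_1$ such that
\begin{equation} \label{separation}
\|(df_{z'})_v^*\,\xi' - \zeta_0\| > \epsilon \quad \text{for all } z' \in \sZ_J,\ v \in \epsilon K,\ \text{and } \xi' \in \Lambda \text{ at } f_{z'}(v).
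\end{equation}
Otherwise, by the continuity of $D(v)^{-1}$, there would be a sequence as in Proposition \ref{closed}, and we would have $\xi \in \Lambda$.

Choose $x_0 \in V_n$ with $\xi(x_0) = -1$. For large $M$ put
\[ \Pi_n = x_0 + M(\ker \xi \cap \pi_nK), \qquad \Pi = \Pi_n + M(\mathrm{id} - \pi_n)K. \]
If a nonzero $\zeta \in V^*$ does not change sign on $\Pi$, then $\zeta(x_0) \neq 0$ and $\|\zeta/\zeta(x_0) + \zeta_0\| = O(1/M)$. The cone $\Lambda$ is stable under all real scalars, and $(df_{z'})_v^*$ is injective. So we can fix $M$ such that, in the situation of (\ref{separation}),
\begin{equation} \label{signs}
(df_{z'})_v^*\,\xi' \text{ takes both signs on } \Pi \text{ whenever } \xi' \neq 0.
\end{equation}

\emph{Step 3: the tests.} Fix a small $\delta_0 > 0$. For $x \in V_n$ near $0$ put $\delta = \delta_0 + \xi(x)$ and consider the test given by $J$ and
\[ C = [0,\delta] \times \Pi, \qquad C' = \{\delta\} \times \Pi, \qquad (\sigma,y) \longmapsto \kappa(x + \sigma y). \]
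Since $\Pi$ is bounded in $V_K$, we may assume that all the points $x + \sigma y$ lie in $\epsilon K$.

At the point $z$, the map from $C$ to the chart $U$ is $(\sigma,y) \mapsto x + \sigma\pi_n(y)$. It is a projection with compact convex fiber, followed by the collapse of $\{0\} \times \Pi_n$. Neither changes the cohomology of a pulled back sheaf. The stalk of the test at $z$ is therefore the group $I(x,\delta)$ for $\Pi_n$. By (M1), the vanishing of these stalks excludes $\xi$ from the singular support.

\emph{Step 4: vanishing.} Let $F \in \sC_1$ and $z' \in \sZ_J$. For $m \geq n$ write $\Pi = \Pi_m \times \Pi^m$, where $\Pi_m = \pi_m\Pi$ and $\Pi^m = (\mathrm{id} - \pi_m)\Pi$. The diameter of $\Pi^m$ in $V$ tends to zero. The pairs $(v,\xi')$ with $v \in x + [0,\delta]\Pi$ and $\xi' \in \Lambda$ nonzero at $f_{z'}(v)$ form a compact set modulo scalars. Hence (\ref{signs}) gives an integer $m$ and a ball $\Omega \subset V$ around $0$ with the following property. For $v \in \Omega + x + [0,\delta]\Pi$ and nonzero $\xi' \in \Lambda$ at $f_{z'}(v)$, the covector $(df_{z'})_v^*\,\xi'$ takes both signs on $\Pi_m + y$ for every $y \in \Pi^m$.

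Pull $F$ back along the submersion from $\Omega \times C$ to the slice given by
\[ (w,\sigma,y) \longmapsto f_{z'}(w + x + \sigma y), \]
and take relative cohomology over the pair $([0,\delta] \times \Pi_m,\{\delta\} \times \Pi_m)$. This gives a sheaf $H$ on $\Omega \times \Pi^m$. Its stalk at $(w,y)$ is the relative cohomology of $f_{z'}^*F$ on the finite-dimensional truncated cone $w + x + [0,\delta](\Pi_m + y)$. By the property above, the restriction of $f_{z'}$ to a neighborhood of this cone in its affine span is non-characteristic for $F$, and (M2) applies to the pullback. So the stalks of $H$ vanish, and $H = 0$ by (S3). The stalk of the test at $z'$ is $\Gamma(\{0\} \times \Pi^m,H) = 0$.
\end{proof}

\subsection{} We now build the projector onto $\sC_1$ out of the tests.

\begin{proposition} \label{projector}
The inclusion $\sC_1 \subset \Sh(\sB)$ has a left adjoint $P_1$, and $P_1$ carries $\sC_2$ into $\sA(S)$.
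\end{proposition}

\begin{proof}
Using the counits, define
\[ Q(F) = \cone\Big( \bigoplus_{\tau \in \Theta_1} \Phi_\tau^L\Phi_\tau(F) \longrightarrow F \Big), \qquad P_1(F) = \colim_n Q^n(F). \]
By the triangle identity, $\Phi_\tau(F) \to \Phi_\tau(QF)$ is null. Since $\Phi_\tau$ preserves colimits, $\Phi_\tau(P_1F) = 0$, so $P_1F \in \sC_1$. The cone of $F \to P_1F$ is built by extensions and colimits from objects $\Phi_\tau^L(A)$. These are left orthogonal to $\sC_1$ by Proposition \ref{tests}. Thus $P_1$ is the left adjoint.

By Lemma \ref{slices}, it remains to show that $\Phi_\tau^L\Phi_\tau$ preserves $\sC_2$. Let $F \in \sC_2$. In view of (\ref{adjoint}), it is enough to show that $F' = q_\sharp\mathrm{pr}^*\Phi_\tau(F)$ lies in $\sC_2$, since the same argument applies to $q'$. We check condition (ii) of Proposition \ref{tests} for type 2.

Take a test $\tau_2 \in \Theta_2$, with compact pair $(C_2,C_2')$, and a point $z_2$ in its domain. These give a map $h : C_2 \to \sB$, and we must show that $\Gamma(C_2,C_2';h^*F') = 0$. Along $h$, the curve and the bundle are canonically constant outside the plugs of type 2. In particular they are constant near the plugs of type 1. The base change of $q$ along $h$ is therefore a projection $C_2 \times M \to C_2$, where $M$ is a fiber of $q$. Writing $a : M \to \mathrm{pt}$, we get from (S1) and (S2)
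\[ \Gamma(C_2,C_2';h^*F') \simeq a_\sharp\,\Gamma\big(C,C';\ \Gamma(C_2,C_2';\widetilde{h}^*F)\big). \]
Here $\widetilde{h} : C_2 \times M \times C \to \sB$ first modifies the bundle underlying $z_2$ on the plugs of type 2, according to the point of $C_2$. It then modifies the result on the plugs of type 1, according to the point of $M \times C$.

The plugs are disjoint, so the two modifications commute. Performing the one of type 1 first defines a map from $M \times C$ to the domain of $\tau_2$. The sheaf $\Gamma(C_2,C_2';\widetilde{h}^*F)$ is the pullback of $\Phi_{\tau_2}(F)$ along this map, and $\Phi_{\tau_2}(F) = 0$.
\end{proof}

A commutative square of categories is \emph{left adjointable} if its horizontal functors have left adjoints, and the canonical transformation commuting these past the vertical functors is an isomorphism.

\begin{theorem} \label{bc}
For a split family and any $(s_1,s_2) \in S_1 \times S_2$, the square of restriction functors
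\[
\begin{tikzcd}
\sA(S_1 \times S_2) \ar{r}{i_1^*} \ar{d}{i_2^*} & \sA(\{s_1\} \times S_2) \ar{d}{i_2^*} \\
\sA(S_1 \times \{s_2\}) \ar{r}{i_1^*} & \sA(\{(s_1,s_2)\})
\end{tikzcd}
\]
is left adjointable.
\end{theorem}

\begin{proof}
Let $d = \dim S_1$. Since $\Lambda$ is non-characteristic, the canonical map $i_1^*[-d] \to i_1^!$ is an isomorphism on both categories in the left column. For $F \in \sA(\{s_1\} \times S_2)$, the sheaf $i_{1*}F$ lies in $\sC_2$, because its restriction to a slice of type 2 is $F$ or $0$. By Proposition \ref{projector}, $P_1i_{1*}F$ lies in $\sA(S)$. So the left adjoint of the top arrow is $P_1i_{1*}[-d]$. Likewise, that of the bottom arrow is $Pi_{1*}[-d]$, where $P$ is the projector onto $\sA(S_1 \times \{s_2\})$.

The functor $i_2^*$ commutes with $i_{1*}$. It carries $\sC_1$ into $\sA(S_1 \times \{s_2\})$, and its right adjoint $i_{2*}$ carries $\sA(S_1 \times \{s_2\})$ into $\sC_1$. Therefore the canonical map $Pi_2^* \to i_2^*P_1$ is an isomorphism. The transformation in the statement is the composition of these two isomorphisms.
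\end{proof}

\section{Conservativity and local constancy}

\subsection{} Over a real base, a non-characteristic sheaf can vanish on one fiber without vanishing on nearby fibers. The complex structure of the fibers rules this out for nilpotent sheaves. We write $F_s$ for the restriction of $F$ to the fiber over $s$.

\begin{lemma} \label{support}
Let $F \in \sA(S)$ and let $O \subset \sB$ be open. If the closed support of $F$ meets the fiber $O_{s_0}$, then $F_s|_{O_s} \neq 0$ for all $s$ in a neighborhood of $s_0$.
\end{lemma}

\begin{proof}
Work in a chart $U_0 \times S$ of $O$. Choose a complex Whitney stratification of $U_0$ whose conormal bundles contain the nilpotent cone at $s_0$. Among the strata meeting $\supp F$ over $s_0$, let $Y$ be one of maximal dimension, and let $y \in Y$ be a point of the support. Near $y$, the part of $\supp F$ over $s_0$ is contained in $Y$.

Write $U_0 = Y \times \Delta$ near $y$, with $\Delta$ a small complex ball. After shrinking $Y$ and $S$ to small balls, the projection $\pi : Y \times \Delta \times S \to Y \times S$ is proper on $\supp F$. No nonzero element of $\Lambda$ at $(y,s_0)$ is pulled back along $\pi$, and the same holds nearby because $\Lambda$ is closed. So $\pi_*F$ is locally constant.

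Each $F_s$ is weakly complex constructible \cite[Theorem 8.5.5]{KS}. Its support thus meets a fiber of $\pi$ in a compact analytic subset of $\Delta$, which is finite. Each stalk of $\pi_*F$ is therefore the direct sum of the stalks of $F$ on the fiber. Some stalk of $F$ is nonzero, so all stalks of $\pi_*F$ are nonzero.
\end{proof}

\begin{proposition} \label{conservative}
In the situation of Lemma \ref{nearby}, suppose that $S'$ is connected and that the fibers over $r > 0$ are smooth. Then for every $s' \in S'$, restriction to the fiber over $(s',0)$ is conservative on $\sA(S' \times \R)$.
\end{proposition}

\begin{proof}
Let $F \neq 0$. By Lemma \ref{nearby}, $F$ has a nonzero stalk at some bundle over $S^\circ = S' \times \R_{>0}$. By \cite{DS}, this bundle has a $B$-reduction whose degree $\lambda$ pairs with every negative root to a number greater than $2g-2$, where $g$ is the genus. Then $\Bun_B^\lambda \to \Bun_G$ is smooth on every fiber over $S^\circ$; this is the case of zero defect in \cite[Proposition 4.1.1]{Cam}. Let $O \subset \sB$ be its open image over $S^\circ$, and put
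\[ \Sigma = \{ s \in S^\circ : F_s|_{O_s} \neq 0 \}. \]
This set is nonempty, and it is open by Lemma \ref{support}.

We claim that for $s \in \Sigma$, the support of $F_s$ contains every bundle induced from a $T$-bundle of degree $\lambda$. Let $F'$ be the pullback of $F_s$ to $\Bun_B^\lambda$, and let $A$ be its support. Consider the projection $\mathfrak{q} : \Bun_B^\lambda \to \Bun_T^\lambda$ and its section $\iota$. A $B$-bundle degenerates to the associated split bundle, so $\mathfrak{q}(A) = \iota^{-1}(A)$. This is a closed analytic subset of the connected smooth stack $\Bun_T^\lambda$.

Suppose it is a proper subset. At a general point of $A$, there is then a nonzero $\zeta \in H^0(\ft \otimes \omega)$ such that $\mathfrak{q}^*\zeta$ is conormal to $A$. Near such a point $F'$ is a nonzero locally constant sheaf on $A$, so $\mathfrak{q}^*\zeta \in \Sing(F')$. Hence $\zeta$ is the image of a nilpotent Higgs field in $H^0((\fg/\fn)_{\sP_B} \otimes \omega)$. That Higgs field takes values in $\fb$ and has nonzero image in $\ft$, which is impossible. The claim follows.

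Since $T$-bundles deform with the curve, the claim and Lemma \ref{support} show that $\Sigma$ is closed in $S^\circ$. Thus $\Sigma = S^\circ$.

Finally, the twisted curve over $(s',0)$ carries a $T$-bundle of type $\eta$ and total degree $\lambda$. Indeed, the fractional degrees prescribed by $\eta$ on the two branches of a node cancel, and the total degree can be adjusted at a smooth point. This bundle deforms to the nearby fibers, so the induced $G$-bundle lies in $\supp F$. By Lemma \ref{support}, $F_{(s',0)} \neq 0$.
\end{proof}

\subsection{} The next statement was conjectured in \cite{NY1}. It is proved in \cite{FK}, for positive genus and simply connected derived group, by means of Eisenstein series and Whittaker coefficients. We deduce it from Theorem \ref{bc} by pinching off the part of the curve where the complex structure varies.

\begin{proposition} \label{lc}
For a family of smooth curves over a contractible manifold $S$, restriction to any fiber $\sA(S) \to \sA(X_s)$ is an equivalence.
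\end{proposition}

\begin{proof}
First let $S$ be a ball or a point, over which the family is obtained by sewing plugs to $W$. Choose disjoint coordinate discs in $W$, and replace them by discs with parameters $q$ in the polydisc $Q_a$ of radius $a$. We claim that for small $a$, independent of $S$,
\begin{equation} \label{schiffer}
\sA(Q_a \times S) \longrightarrow \sA(\{0\} \times S) \quad \text{is an equivalence.}
\end{equation}

To see this, fill each of the new holes in another way: by a neck with parameter $b(r)$, followed by the annulus $1 \leq |v^k| \leq 2$, followed by a disc with parameter $q'$ and boundary coordinate $2/v^k$. This is a split family over $Q_{1/4} \times (\R \times S)$, where we identify the factors with Euclidean spaces. For $r = 0$ the last disc lies on a projective line with a single node, so the family is constant in $q'$. Hence restriction to $q' = 0$ is an equivalence over any point of $\{0\} \times S$. By Theorem \ref{bc}, the unit and counit of the adjunction for
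\[ \sA(Q_{1/4} \times \R \times S) \longrightarrow \sA(\{0\} \times \R \times S) \]
become isomorphisms over such a point. By Proposition \ref{conservative} they are isomorphisms.

For $r > 0$, the filling is just the disc with parameter $q = q'b(r)^{2k}/4$. The resulting map $Q_{1/4} \times \R_{>0} \to Q_a$, with $a = c^{2k}/16$, is a trivial fibration in intervals. Lemma \ref{nearby} now gives (\ref{schiffer}).

Fix $s_0 \in S$, and choose the discs so that $Q_a \times \{s_0\}$ is a miniversal deformation of $X_{s_0}$. Near $(0,s_0)$, the family over $Q_a \times S$ is pulled back from this one by a smooth map $m$ with $m(q,s_0) = q$. Fix a small $a$, and let $S'$ be any ball or point in a sufficiently small neighborhood of $s_0$. For $j = 2,4$ put
\[ U_j = \{ (q,s) \in Q_{5a} \times S' : m(q,s) \in Q_{ja} \}. \]
Then $(q,s) \mapsto (m(q,s),s)$ identifies $U_j$ with $Q_{ja} \times S'$, so $\sA(U_j) \simeq \sA(Q_{ja} \times \{s_0\})$. Moreover,
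\[ Q_a \times S' \subset U_2 \subset Q_{3a} \times S' \subset U_4. \]
By (\ref{schiffer}), the composition of any two consecutive restriction functors in this chain is an equivalence. Hence all three are equivalences. Applying (\ref{schiffer}) once more, pullback along $m(0,-)$ is an equivalence $\sA(Q_{4a} \times \{s_0\}) \to \sA(S')$ for all such $S'$. So $\sA$ is a locally constant sheaf of categories on $S$ with stalks $\sA(X_s)$, and the proposition follows.
\end{proof}

\section{The gluing functor}

\subsection{} \label{input} Let $\fX$ be as in \ref{setting}. We recall the construction of $\alpha$ from \cite[\S 1.4.4 and Theorem 1.4.5]{NY1}.

For $n \geq 0$, let $X(n)$ be the twisted curve obtained from $X_0$ by inserting a chain of $n$ copies of $[\mathbb{P}^1/\mu_k]$ at each point of $R$. It is the central fiber of a family $\fX^{[n]}$ with parameters $t_0,\ldots,t_n$, in which $t_i$ smooths the $i$-th node of every chain. This family is a modification of the pullback of $\fX$ along $t = (t_0 \cdots t_n)^k$. Over a node $xy = t$ of $\fX$ it has orbifold charts $u_iv_i = t_i$, where $v_iu_{i+1} = 1$, $x = u_0^k$ and $y = v_n^k$. For $m \geq 0$, it is constant with fiber $X(m)$ over each face of the positive orthant on which exactly $m+1$ parameters vanish.

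Let $\sA^n$ be the category of nilpotent sheaves on $\Bun_G(X(n))$, and put $\sA^{-1} = \sA(\fX_{>0})$. The result of Nadler and Yun that we use has two parts.

\begin{itemize}
\item[(NY1)] Nearby cycles in the variables $t_i$ are the cofaces $d^i : \sA^{n-1} \to \sA^n$ of an augmented semi-cosimplicial category $\sA^\bullet$. The commutation of cofaces is given by the canonical comparison of iterated nearby cycles.
\item[(NY2)] In degrees $n \geq 0$, the left adjoints of the cofaces form the bar complex which computes the tensor product $\sA(X_-,R) \otimes_{\sH^{\otimes R}} \sA(X_+,R)$. Its terms are tensor products over the category of locally constant sheaves on $T^R$.
\end{itemize}

The colimit of the left adjoints is the limit of the cofaces. The functor $\alpha$ is by definition the left adjoint of
\[ \rho : \sA^{-1} \longrightarrow \lim_{n \geq 0} \sA^n \;\simeq\; \sA(X_-,R) \underset{\sH^{\otimes R}}{\otimes} \sA(X_+,R). \]

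\begin{theorem} \label{main}
For every connected reductive group $G$, every family $\fX$ as in \ref{setting}, and every $t > 0$, the gluing functor and the restriction functor
\[ \sA(X_-,R) \underset{\sH^{\otimes R}}{\otimes} \sA(X_+,R) \overset{\alpha}{\longrightarrow} \sA(\fX_{>0}) \longrightarrow \sA(X_t) \]
are equivalences.
\end{theorem}

\subsection{} We first translate the preceding sections into statements about $\sA^\bullet$.

\begin{lemma} \label{squares}
The cofaces of $\sA^\bullet$ preserve colimits, and $d^0 : \sA^{-1} \to \sA^0$ is conservative. For $1 \leq j \leq n$ the square
\[
\begin{tikzcd}
\sA^{n-2} \ar{r}{d^{j-1}} \ar{d}{d^0} & \sA^{n-1} \ar{d}{d^0} \\
\sA^{n-1} \ar{r}{d^j} & \sA^n
\end{tikzcd}
\]
is left adjointable.
\end{lemma}

\begin{proof}
Substitute $t_i = b(r_i)$. This shrinks the positive rays to small intervals, which does not change the categories: the families of nodal curves involved are constant, and for smooth curves we have Proposition \ref{lc}. By Lemma \ref{nearby}, the cofaces become restriction functors. So they preserve colimits, and conservativity is Proposition \ref{conservative}. The square becomes the square of restrictions from the $(r_j,r_0)$-plane to its axes and origin, the other parameters being zero.

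If $n \geq 2$, this plane lies over $t = 0$. The family over it is obtained from a fixed surface by sewing in necks, with parameters that are zero or constant multiples of $t_j$ or $t_0$. It is split, and Theorem \ref{bc} applies.

Let $n = 1$. By versality, $\fX$ is obtained near $t = 0$ by sewing to a fixed surface some annuli $xy = c_l(t)\,t$ with $c_l(0) \neq 0$, and some discs with parameters $q_l(t)$. The family $\fX^{[1]}$ is obtained by putting $t = (t_0t_1)^k$ and replacing each annulus by two necks joined by a fixed annulus. Their parameters are constant multiples of $c_l(t)^{1/k}t_0$ and $t_1$.

Replace $c_l(t)$ and $q_l(t)$ by $c_l(\sigma t)$ and $q_l(\sigma t)$, where $\sigma \in (-1,2)$. This gives a family over $(-1,2) \times \R^2$. It is the given family for $\sigma = 1$, it is split for $\sigma = 0$, and it is independent of $\sigma$ over the two axes. Consider the square of restrictions for this larger family. Its restriction to any value of $\sigma$ is an equivalence at all four corners. At the upper left corner this follows from Lemma \ref{nearby} and Proposition \ref{lc}, and at the other three from the independence of $\sigma$. The squares for $\sigma = 0$ and $\sigma = 1$ are therefore equivalent, and Theorem \ref{bc} applies to the former.
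\end{proof}

What remains is a descent argument.

\begin{proof}[Proof of Theorem \ref{main}]
The restriction functor is an equivalence by Proposition \ref{lc}. The right adjoint $\rho$ of $\alpha$ is conservative by Lemma \ref{squares}. It therefore suffices to show that the unit $\mathrm{id} \to \rho\alpha$ is an isomorphism.

Let $\sD^\bullet$ be the augmented semi-cosimplicial category with $\sD^n = \sA^{n+1}$ and with all cofaces except $d^0$. Then $d^0$ defines a map $\delta : \sA^\bullet \to \sD^\bullet$. Let $\rho_\sD : \sD^{-1} \to \lim_{n \geq 0} \sD^n$ be the augmentation, with left adjoint $\alpha_\sD$. By (NY2), the left adjoints in $\sD^\bullet$ form the bar complex in which $\sA(X_-,R)$ is replaced by the free $\sH^{\otimes R}$-module that it generates. This augmented complex is split, so $\rho_\sD$ is an equivalence.

Let $f_n : \sA^{-1} \to \sA^n$ and $g_n : \sD^{-1} \to \sD^n$ be the structure maps. For $x = (x_n) \in \lim \sA^n$ we have $\alpha(x) = \colim f_n^L(x_n)$, and similarly for $\alpha_\sD$. Pasting the squares of Lemma \ref{squares} gives $g_n^L\delta \simeq \delta f_n^L$. Since $\delta$ preserves colimits, the canonical map $\alpha_\sD\delta \to \delta\alpha$ is an isomorphism. Consequently $\delta$ carries the unit $x \to \rho\alpha(x)$ to the unit $\delta x \to \rho_\sD\alpha_\sD(\delta x)$, which is an isomorphism.

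It remains to see that $\delta : \lim \sA^n \to \lim \sD^n$ is conservative. An object of $\lim \sA^n$ vanishes if its component in $\sA^0$ does, so it is enough to treat $d^0 : \sA^0 \to \sA^1$. By (NY2), its left adjoint is the action of $\sH^{\otimes R}$ on the first factor. This is essentially surjective because $\sH$ has a unit. Hence $d^0$ is conservative.
\end{proof}

\begin{corollary} \label{genuszero}
Let $X$ be a connected smooth projective curve of genus $g$, and let $R \subset \mathbb{P}^1$ consist of $g+1$ points. Then
\[ \sA(X) \;\simeq\; \sA(\mathbb{P}^1,R) \underset{\sH^{\otimes R}}{\otimes} \sA(\mathbb{P}^1,R). \]
\end{corollary}

\begin{proof}
In $\mathbb{P}^1 \times \mathbb{P}^1$, let $X_-$ be the graph of the zero function, and let $X_+$ be the graph of a rational function of degree $g+1$ vanishing on $R$. A general pencil through $X_- \cup X_+$ has smooth total space, and its general member is smooth and connected of genus $g$. Choose a coordinate on the pencil so that the positive ray avoids the other singular members. Theorem \ref{main} gives the formula for the fibers over this ray. The moduli space of curves of genus $g$ is connected, so Proposition \ref{lc} gives it for $X$.
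\end{proof}

\end{document}
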